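# Decoherence in a Gas of Light Particles

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study a heavy quantum particle in a dilute gas of $N$ independent light particles. The interaction is a point interaction in dimension one, or a bounded potential of compact support in dimension three. The mass ratio $\epsilon$ is small, the collision rate is of order one, and $N$ is arbitrarily large.

Starting from the Schrödinger equation, we prove that the reduced density matrix of the heavy particle follows the master equation of collisional decoherence. The error in trace norm is $O(\epsilon^{1-\eta})$ for every $\eta>0$, uniformly in $N$ and up to times that diverge as $\epsilon\to0$. The exponent 1 is optimal. We also find the wave function after finitely many successive collisions with an error $O(\epsilon)$, and we compute the damping of interference fringes by the gas.

## 1. Introduction

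A light particle that scatters off a heavy one carries away information on the position of the scatterer, and the interference of the heavy particle is reduced. Joos and Zeh ([JZ]) described such a collision by the instantaneous map
$$f(R)g(r)\mapsto f(R)\,(S(R)g)(r),$$
where $S(R)$ is the scattering operator for a centre fixed at $R$. In a gas the collisions repeat. If they are assumed to be independent and not to overlap, the kernel $\rho(R,R')$ of the reduced density matrix decays at a rate $F(R-R')$ determined by the cross section. This is the master equation of collisional decoherence ([JZ], [GF], [HS]).

Dürr, Figari and Teta ([DFT]) derived the single collision from the Schrödinger equation. For one light particle and a $\delta$-interaction on the line, they found the wave function and the reduced density matrix with an error $(A/t+B)\epsilon$, where $\epsilon$ is the mass ratio. They proposed their model as a step towards a three dimensional gas. The two-body analysis was extended to dimension three in [AFFT1], [CCF], to second order in $\epsilon$ in [C], and to incoming states in [AHN].

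The closest many-body result is [AFFT2]. It treats a fixed number of particles, smooth potentials in dimension three, and collisions that all take place at the initial time. The error is $C\sqrt{\epsilon/t}$, with a constant that grows with $N$. The limit $N\to\infty$ and the master equation are explicitly left open there.

Gomez and Hauray ([GH]) obtain a Lindblad equation in dimension one, taking a Poisson sequence of instantaneous collisions as their model. The low density limit of [D] starts from a hamiltonian, but concerns a system with finitely many levels. The results of [AE], [DRS] concern weak coupling to a boson field.

Here we derive the master equation from the many-body Schrödinger equation, both for the interaction of [DFT] and in dimension three. To our knowledge this is the first such derivation. Its main features are the following.

1. The estimate is uniform in $N$, so it holds in the thermodynamic limit.
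2. The interaction is not assumed to be weak, and no Markov or binary collision hypothesis is made.
3. The error is $O(\epsilon^{1-\eta})$ for every $\eta>0$, nearly the rate found in [DFT] for one collision. An error $o(\epsilon)$ is impossible.

The proof uses the fact that a mixed state can be decomposed into pure states in many ways, as in the heuristic derivation of [HS]. The Gaussian packets used there are inconvenient in dimension three, since very many of them cover the heavy particle at once. We use instead incoming spherical shells, labelled by a momentum scale, a partial wave and an arrival time. Packets labelled by arrival times are familiar in mesoscopic transport ([ML]). Only a few of our shells reach the heavy particle, and with high probability they do so one at a time.

The reader should note that the gas has Maxwell-Boltzmann statistics, and that the reduced density matrix includes the average over the initial positions of the light particles. Friction is not visible at our order of approximation.

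Section 2 contains the model and the main results. In Section 3 we compute the decoherence effect and show that the exponent is optimal. Section 4 contains the proofs of the theorems. The one-body scattering estimates are collected in the appendix.

## 2. Master equation for small mass ratio

We set $\hbar$ and the heavy mass equal to one, so that the light mass is $\epsilon$. With $P=-i\nabla_R$ and $p_j=-i\nabla_{r_j}$, the hamiltonian in $L^2(\mathbb R^{d(N+1)})$ is
$$H=\frac12P^2+\frac1\epsilon\sum_{j=1}^N\Big(\frac12p_j^2+V(r_j-R)\Big).\tag{2.1}$$
We consider two cases.

- $d=1$ and $V=\alpha\delta_0$ with $\alpha>0$. Then $H$ is defined by its quadratic form on $H^1$, and for $N=1$ it is the hamiltonian of [DFT]. In this case we put $a=1$.
- $d=3$, $V$ is real, bounded and supported in $|x|\le a$, and zero is neither an eigenvalue nor a resonance of $-\frac12\Delta+V$. The last condition holds for every $V\ge0$ (see the appendix).

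Fix $\lambda>0$ and two normalized Schwartz functions $f,g$. Each light particle starts in a translate of $g$, with centre uniformly distributed in a bounded measurable set $\Lambda$. The initial state is therefore
$$|f\rangle\langle f|\otimes\sigma^{\otimes N},\qquad \sigma=\frac1{|\Lambda|}\int_\Lambda dy\,|g(\cdot-y)\rangle\langle g(\cdot-y)|,\tag{2.2}$$
and we assume
$$N/|\Lambda|=\lambda\epsilon,\qquad \Lambda\supset\{|y|\le\epsilon^{-2}\}.\tag{2.3}$$
The light particles have speed of order $1/\epsilon$, so this density gives a collision rate of order one. A centred Gaussian $g$ describes a thermal gas, but no symmetry of $g$ is required. We denote by $\rho(t)$ the reduced density matrix of the heavy particle at time $t$.

We collect some notation. The unitary Fourier transform of $u$ is $\tilde u$, and $\|\cdot\|_1$ is the trace norm. We write momenta as $\mathbf k=k\omega$ with $k\ge0$ and $\omega\in S^{d-1}$, where $S^0=\{\pm1\}$ carries the counting measure. We set
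$$c=\frac1{1+\epsilon},\qquad h_\gamma=-\frac12\Delta+\gamma V,\qquad u_s=e^{-ish_0}u,\qquad K=\epsilon H.$$
The operator $K_0$ is $K$ without the interaction. Further,
$$\Omega_\gamma=\operatorname*{s-lim}_{s\to-\infty}e^{ish_\gamma}e^{-ish_0},\qquad \Omega'_\gamma=\operatorname*{s-lim}_{s\to+\infty}e^{ish_\gamma}e^{-ish_0},\qquad S_\gamma=(\Omega'_\gamma)^*\Omega_\gamma .$$
We write $S=S_1$ and $S(R)=e^{-iR\cdot p}Se^{iR\cdot p}$, and $S_j(R)$ is this operator acting on $r_j$. On the sphere of radius $k$ in momentum space, $S-1$ has a smooth kernel $A_k(\omega,\omega')$, bounded by $C(1+k)$.

The rate of momentum transfers is the measure $\nu$ on $\mathbb R^d$ defined by
$$\int\varphi\,d\nu=\lambda(2\pi)^{d-1}\int_0^\infty k\,dk\int d\omega\,d\omega'\,|A_k(\omega,\omega')|^2\,|\tilde g(k\omega')|^2\,\varphi(k\omega'-k\omega).\tag{2.4}$$
It is finite and has moments of all orders. Put $F(y)=\int\nu(dq)(1-e^{iq\cdot y})$. Explicitly,
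$$F(y)=\lambda\int_{\mathbb R}dp\,|\tilde g(p)|^2\,\frac{\alpha^2|p|}{\alpha^2+p^2}\,(1-e^{2ipy})\qquad(d=1),\tag{2.5}$$
$$F(y)=\lambda\int d\mathbf k\,|\tilde g(\mathbf k)|^2\,k\int d\omega\,|\mathsf f(k\omega,\mathbf k)|^2\,(1-e^{i(\mathbf k-k\omega)\cdot y})\qquad(d=3),\tag{2.6}$$
where $\mathsf f(k\omega,k\omega')=2\pi A_k(\omega,\omega')/(ik)$ is the scattering amplitude. Let $\rho^a(t)$ solve
$$\partial_t\rho^a(R,R')=-\frac i2[P^2,\rho^a](R,R')-F(R-R')\rho^a(R,R'),\qquad\rho^a(0)=|f\rangle\langle f|.\tag{2.7}$$

**Theorem 1.** *For every $\eta\in(0,1)$ there are $C,\epsilon_0>0$, depending only on $\eta,\lambda,V,f,g$, such that*
$$\|\rho(t)-\rho^a(t)\|_1\le C\,\epsilon^{1-\eta}\tag{2.8}$$
*for all $\epsilon<\epsilon_0$, all $N,\Lambda$ satisfying (2.3), and all $0\le t\le\epsilon^{-\eta/100}$.*

**Remark 1.** The rate (2.6) has the normalization found in [HS], which differs from that of [GF] by a factor $2\pi$.

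**Remark 2.** The last term of (2.7) equals $\int\nu(dq)(e^{iq\cdot R}\rho^ae^{-iq\cdot R}-\rho^a)$, a bounded Lindblad generator. Its Dyson series shows that $\rho^a(t)$ is the average state of a free particle which receives kicks $q_i$ at times $t_i$, distributed as a Poisson process of intensity $dt\,\nu(dq)$. Given the kicks, this state is $f_t=e^{-itP^2/2}f$ translated by
$$\sum_i(t-t_i)q_i\ \text{ in position},\qquad\sum_iq_i\ \text{ in momentum}.\tag{2.9}$$

For finitely many successive collisions, the same proof gives the full wave function, without the loss $\epsilon^{-\eta}$.

**Theorem 2.** *Fix $N$, times $0<t_1<\dots<t_N<t$, and functions $g_j$ with $\tilde g_j\in C_0^\infty(\mathbb R^d\setminus\{0\})$. Let $\psi_0=f\otimes\bigotimes_je^{it_jh_0/\epsilon}g_j$, $H_0=K_0/\epsilon$, and*
$$\psi^a(t)=e^{-i(t-t_N)H_0}S_N(R)\cdots e^{-i(t_2-t_1)H_0}S_1(R)\,e^{-it_1H_0}\psi_0 .$$
*Then $\|e^{-itH}\psi_0-\psi^a(t)\|\le C\epsilon$, with $C$ independent of $\epsilon\in(0,1)$.*

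The light particles in Theorem 2 are incoming, as in [AHN]. In [DFT] and [AFFT2] they start next to the heavy particle, and a wave operator appears in place of $S$.

## 3. Size of decoherence in the gas

Theorem 1 determines the Fourier transform of the Wigner function of the heavy particle.

**Corollary 3.** *Under the assumptions of Theorem 1, for all $\zeta,y\in\mathbb R^d$,*
$$\Big|\mathrm{Tr}\big(e^{i(\zeta\cdot R+y\cdot P)}\rho(t)\big)-e^{-\int_0^tF(y+t'\zeta)\,dt'}\,\langle f_t,e^{i(\zeta\cdot R+y\cdot P)}f_t\rangle\Big|\le C\epsilon^{1-\eta}.\tag{3.1}$$

**Proof.** The translation (2.9) multiplies the expectation in $f_t$ by $\prod_ie^{iq_i\cdot(y+(t-t_i)\zeta)}$. The Poisson average of this product is the exponential in (3.1). Now apply (2.8). $\Box$

As an example, take $d=1$ and the heavy state of [DFT], a superposition of two packets centred at $\mp R_0$ with momenta $\pm P_0$. Without the gas they meet at $t_0=R_0/P_0$ and produce fringes of wave number $2P_0$. Put $y=0$ and $\zeta=2P_0$ in (3.1). Up to $O(\epsilon^{1-\eta})$, the gas multiplies this Fourier component of the position density by a factor of modulus
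$$\exp\Big[-\lambda t_0\int dp\,|\tilde g(p)|^2\frac{\alpha^2|p|}{\alpha^2+p^2}\Big(1-\frac{\sin4pR_0}{4pR_0}\Big)\Big].\tag{3.2}$$
For large $R_0$ the exponent is asymptotic to minus the mean number of reflections before $t_0$. The partial decoherence caused by one particle thus becomes an exponential suppression.

We next show that the exponent in (2.8) cannot exceed 1. The reason is that the true decay starts more slowly than an exponential.

**Proposition 4.** *If $F\not\equiv0$, there are $s,c_1>0$ such that $\|\rho(\epsilon s)-\rho^a(\epsilon s)\|_1\ge c_1\epsilon$ for all small $\epsilon$ and all $N,\Lambda$ satisfying (2.3).*

**Proof.** Let $v\in L^2(\mathbb R^d;\ell^2)$ be a purification of $\sigma$, and put $\Phi(s)=e^{-isK_0}(f\otimes v^{\otimes N})$. By (2.2) and (2.3),
$$N\big(|v_s(r)|^2+|\nabla v_s(r)|^2\big)\le C\epsilon.\tag{3.3}$$
We claim that, for small $s$,
$$\|e^{-isK}\Phi(0)-\Phi(s)\|^2\le C\epsilon s^{3/2}.\tag{3.4}$$
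For $d=3$, (3.3) gives $\|\sum_jV(r_j-R)\Phi\|^2\le C\epsilon$, and Duhamel's formula proves (3.4).

For $d=1$, put $b=\sqrt s$. Choose $\varphi\in C_0^\infty(-1,1)$ with $0\le\varphi\le1$ and $\varphi=1$ near 0, and let
$$J=\prod_j\Big(1+c\alpha|r_j-R|\,\varphi\big((r_j-R)/b\big)\Big).$$
The $\delta$-terms in $K_0(J\Phi)$ cancel the interaction, so $J\Phi\in D(K)$. Let $I_j$ be the indicator of $|r_j-R|\le b$, and $\mathcal N=\sum_jI_j$. For small $b$ we have $|J-1|\le Cb\,\mathcal N2^{\mathcal N}$ and
$$|(KJ-JK_0)\Phi|\le C2^{\mathcal N}\Big(b^{-1}\mathcal N^2|\Phi|+\mathcal N|\nabla_R\Phi|+\sum_jI_j|\nabla_{r_j}\Phi|\Big).$$
Given $R$, the variable $\mathcal N$ is binomial with mean at most $C\epsilon b$. Together with (3.3), this gives $\|(J-1)\Phi\|^2\le C\epsilon b^3$ and $\|(KJ-JK_0)\Phi\|^2\le C\epsilon/b$ throughout $[0,s]$. Duhamel's formula for $J\Phi$ now gives (3.4).

At $t=\epsilon s$, (3.4) implies $1-\langle f_t,\rho(t)f_t\rangle\le C\epsilon s^{3/2}$. On the other hand, (2.7) gives
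$$1-\langle f_t,\rho^a(t)f_t\rangle=c_0t+o(t),\qquad c_0=\int\nu(dq)\big(1-|\langle f,e^{iq\cdot R}f\rangle|^2\big)>0 .$$
It suffices to fix $s$ with $C\sqrt s<c_0/2$. $\Box$

## 4. Proof of theorems 1 and 2

The proof consists of four lemmas. The first treats one collision, and the second a train of collisions. The third represents the gas as a random train, and the fourth computes the average.

We use the fast time $s$, whose generator is $K$. Fix $\eta\in(0,1)$ and put
$$L=\epsilon^{-\eta/25},\qquad t\le L^{1/4},\qquad\tau=t/\epsilon,\qquad\kappa_*=\epsilon^{1/2}L^9,\qquad w_\kappa=L^3/\kappa^2 .$$
Then $\epsilon L^{25}\le1$, and
$$\epsilon w_\kappa L^{14}\le1,\qquad\epsilon L^4/\kappa\le1\qquad(\kappa\ge\kappa_*).\tag{4.1}$$
Throughout, $\epsilon$ is small. A quantity is *negligible*, written $O(\epsilon^\infty)$, if it is $O(\epsilon^m)$ for every $m$, or equivalently $O(L^{-m})$ for every $m$. The constants in the lemmas do not depend on $N,\Lambda,t$, or on the scales and arrival times of the packets.

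We replace $f$ by a normalized smooth truncation with momentum support in $|P|\le L$. This changes all the states in the theorems by a negligible amount and keeps the Schwartz seminorms of $f$ bounded.

For $\kappa_*\le\kappa\le L$, a unit vector $u\in L^2(\mathbb R^d)$ is called a *$\kappa$-packet* if
$$\operatorname{supp}\tilde u\subset\{\kappa/2\le k\le2\kappa\},\qquad|\partial^\beta\tilde u|\le C_\beta\,\epsilon^{-C}(L^2/\kappa)^{|\beta|}\quad\text{for all }\beta,\tag{4.2}$$
with $C$ independent of $\beta$. Lemma 9 in the appendix shows that such a packet completes its collision during $|s|\le w_\kappa$.

In the first lemma there is one light particle, and an auxiliary Hilbert space $\mathcal K$ stands for the others. We use
$$x=r-R,\qquad X=R+c\epsilon x,\qquad Q=P+p,\qquad D=e^{-ic\epsilon\,x\cdot Q}.$$
Here $X$ is the centre of mass, and $x$ commutes with $Q$. The replacement of $R$ by $X$ in the proof is the device of [DFT, Lemma 4].

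**Lemma 5.** *Let $u$ be a $\kappa$-packet and $w=w_\kappa$. Let $\phi\in L^2(\mathbb R^d;\mathcal K)$ be a unit vector with momentum support in $|P|\le L^7/2$ and $\|1_{|R|>L}\phi\|\le\delta$. Put $\Phi^-=\phi\otimes u$, $\Phi^+=S(R)\Phi^-$, and*
$$\mathcal E=\|(D-1)\Phi^-\|+\|(D-1)\Phi^+\|+\epsilon(1+\kappa).$$
*There is a solution $\Xi(s)\in D(K)$ of $i\partial_s\Xi=K\Xi$, with the same reduced state on $\mathcal K$ as $\phi$, such that*
$$\|\Xi(\pm w)-e^{\mp iwK_0}\Phi^\pm\|\le C\mathcal E+C\delta+O(\epsilon^\infty),\tag{4.3}$$
$$\|1_{|R|>3L}\Xi(s)\|\le C\delta+O(\epsilon^\infty),\qquad\||P|^{5/4}\Xi(s)\|\le\epsilon^{-C}\qquad(|s|\le w).\tag{4.4}$$
*Moreover,*
$$\mathcal E\le C\epsilon L^{11}/\kappa+C\delta+O(\epsilon^\infty).\tag{4.5}$$

**Proof.** Write $u^y=u(\cdot+y)$. Then $\Phi^-=\phi(R)u^R(x)$ and $\Phi^+=\phi(R)(Su^R)(x)$. The operator $D^{-1}$ replaces $R$ by $X$ at fixed $x$, so
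$$D^{-1}\Phi^-=\phi(X)u^X(x),\qquad D^{-1}\Phi^+=\phi(X)(Su^X)(x).$$
In the variables $(X,x)$ we have $Q=-i\nabla_X$ and $K=\frac{c\epsilon}2Q^2+c^{-1}h_c$. Hence
$$\Xi(s)=e^{-isc\epsilon Q^2/2}\big[\phi(X)\,(\Omega_c\,u^X_{s/c})(x)\big]\tag{4.6}$$
is an exact solution. Since $\Omega_c$ is an isometry, its reduced state on $\mathcal K$ is that of $\phi$.

For $|X|\le L$, the function $u^X$ is a $\kappa$-packet and we apply Lemma 9 (i), (iii). The region $|X|>L$ contributes at most $2\delta$. This gives
$$\|\Xi(\pm w)-e^{\mp iwK_0}D^{-1}\Phi^\pm\|\le C\epsilon(1+\kappa)+2\delta+O(\epsilon^\infty),$$
and (4.3) follows.

The vectors $\Phi^\pm$ and $\Xi(s)$ are supported in $|Q|\le L^7$, because all the operators used to construct them from $\Phi^-$ commute with $Q$. By Lemma 9 (i), (iv), their norms on $\{|x|>L^4/\kappa\}$ are at most $\delta+O(\epsilon^\infty)$. On the remaining region $|c\epsilon\,x\cdot Q|\le\epsilon L^{11}/\kappa$, which proves (4.5).

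Take $\vartheta\in C_0^\infty$ with $0\le\vartheta\le1$ and $\vartheta=1$ on the unit ball. In (4.6) we may insert the factor $\vartheta(Q/L^7)$. By (4.1), the kernel of $e^{-isc\epsilon Q^2/2}\vartheta(Q/L^7)$ is bounded by $C_mL^{7d}(1+L^7|X-X'|)^{-m}$ for $|s|\le w$. Thus $\|1_{|X|>2L}\Xi(s)\|\le\delta+O(\epsilon^\infty)$. Since $|R-X|\le1$ when $|x|\le L^4/\kappa$, the first bound in (4.4) follows.

Finally, $P=cQ+i\nabla_x$, and $\Xi(s)$ lies in the spectral subspace $0\le h_c\le2L^2$. The second bound therefore follows from (5.4). $\Box$

We return to $N$ light particles. Let $n\le\min(N,L^5)$, let $u_j$ be a $\kappa_j$-packet for $j\le n$, and suppose that the windows
$$W_j=[T_j-w_{\kappa_j},\,T_j+w_{\kappa_j}]$$
are disjoint and contained in $[0,\tau]$. The other particles, if any, are in a mixed state with a purification $v\in H^2(\mathbb R^d;\ell^2)$. We assume that, for $0\le s\le\tau$,
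$$\mu(r,s):=N\big(|v_s(r)|^2+|\nabla v_s(r)|^2\big)\le C,\qquad\mu(r,s)=O(\epsilon^\infty)\ \text{ for }|r|\le5L.\tag{4.7}$$
Let $\Phi(s)$ start from
$$\Phi(0)=f\otimes\bigotimes_{j\le n}e^{iT_jh_0}u_j\otimes v^{\otimes(N-n)},$$
evolve with $K_0$, and be multiplied by $S_j(R)$ at time $T_j$.

The operator $S_j(R)$ commutes with $P+p_j$ and with $|p_j|$, so it enlarges the support in $|P|$ by at most $4L$. Therefore
$$\Phi(s)\ \text{ is supported in }\ |P|\le L+4L^6\le L^7/2.\tag{4.8}$$
Just before $T_j$ the state has the form $\phi_j\otimes u_j$ required in Lemma 5. We call $\mathcal E_j$ the corresponding value of $\mathcal E$.

**Lemma 6.** *With $\delta=\sup_{0\le s\le\tau}\|1_{|R|>L}\Phi(s)\|$, one has*
$$\|e^{-i\tau K}\Phi(0)-\Phi(\tau)\|\le C\sum_{j\le n}\mathcal E_j+\epsilon^{-C}\delta^{1/5}+O(\epsilon^\infty).$$

**Proof.** Divide $[0,\tau]$ into the $n$ windows and the $n+1$ gaps, and let $[s_1,s_2]$ be one of these intervals.

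- On a gap, put $\Xi=\Phi$ and call all light particles passive.
- On $W_i$, let $\Xi$ be the solution of Lemma 5 for particle $i$, centred at $T_i$. The other light particles evolve freely and are called passive.

In both cases $i\partial_s\Xi=K'\Xi$, where $K'$ is $K$ without the interactions of the passive particles. Also $\Xi=\Xi'\otimes v_s^{\otimes(N-n)}$, with $\Xi'$ depending on $R,r_1,\dots,r_n$. In (4.9), (4.10) and the estimates of their terms, $j$ runs over the passive particles.

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $|x|\le a$ and $\chi=1$ on $|x|\ge a+1$. Put $J=\prod_j\chi(r_j-R)$. This function vanishes on the supports of the omitted interactions. Integration by parts in the quadratic form therefore gives $J\Xi\in D(K)$ and $KJ\Xi=JK'\Xi+[K_0,J]\Xi$. By Duhamel's formula,
$$\|e^{-i(s_2-s_1)K}\Xi(s_1)-\Xi(s_2)\|\le\sum_{l=1,2}\|(1-J)\Xi(s_l)\|+\int_{s_1}^{s_2}\|[K_0,J]\Xi\|\,ds.\tag{4.9}$$
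If $I_j$ is the indicator of $|r_j-R|\le a+1$, then pointwise
$$|(1-J)\Xi|+|[K_0,J]\Xi|\le C\sum_jI_j|\nabla_{r_j}\Xi|+C\Big(\sum_jI_j\Big)^2\big(|\Xi|+|\nabla_R\Xi|\big).\tag{4.10}$$
We split the last sum using $(\sum_jI_j)^2\le2n\sum_{j\le n}I_j+2(\sum_{j>n}I_j)^2$.

*The terms with $j\le n$.* Particle $j$ has the same reduced state in $\Xi(s)$ as in $\Phi(s)$. Before $T_j$ this state is $e^{-i(s-T_j)h_0}u_j$. After $T_j$ it is the mixture of the states $e^{-i(s-T_j)h_0}S(R)u_j$ with weight $|\phi_j(R)|^2dR$. Since $|s-T_j|\ge w_{\kappa_j}$, Lemma 9 (i), (ii) and (4.4) give
$$\|1_{|r_j|<6L}\Xi'\|\le\delta+O(\epsilon^\infty),\qquad\|1_{|R|>3L}\Xi'\|\le C\delta+O(\epsilon^\infty).$$

In each of the variables $z=R$ and $z=r_j$ we have $\|\Xi'\|_{H_z^{5/4}}\le\epsilon^{-C}$, by (4.4), (4.8) and $|p_j|\le2L$. We apply
$$\|\nabla_z(\zeta\Xi')\|\le\|\zeta\Xi'\|^{1/5}\,\|\zeta\Xi'\|_{H_z^{5/4}}^{4/5}$$
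with smooth cutoffs $\zeta$ supported in the two regions above. It follows that, on each of the sets $\{|r_j|\le5L\}$ and $\{|R|\ge4L\}$, the norms of $\Xi'$, $\nabla_R\Xi'$ and $\nabla_{r_j}\Xi'$ are at most
$$\delta'=\epsilon^{-C}\delta^{1/5}+O(\epsilon^\infty).$$
These two sets cover the support of $I_j$. Hence the terms with $j\le n$ in (4.10) have norm at most $Cn^2\delta'$.

*The terms with $j>n$.* Put $\bar\mu(R)=\int_{|r-R|\le a+1}\mu(r,s)\,dr\le C$. For fixed $R$, the $I_j$ are independent under the probability density $\prod_{j>n}|v_s(r_j)|^2$, and their sum has mean at most $\bar\mu(R)$. Its fourth moment is thus at most $C\bar\mu(R)$. Expanding the square, we also get
$$\int\Big(\sum_{j>n}I_j|\nabla v_s(r_j)|\prod_{l>n,\,l\ne j}|v_s(r_l)|\Big)^2\prod_{l>n}dr_l\le\bar\mu(R)+\bar\mu(R)^2 .$$
So these terms have norm at most $C\|\bar\mu^{1/2}(|\Xi'|+|\nabla_R\Xi'|)\|$, with $C$ independent of $N$. By (4.7), $\bar\mu$ is negligible for $|R|\le4L$. This norm is therefore at most $C\delta'+O(\epsilon^\infty)$.

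We now sum (4.9) over the $2n+1$ intervals, using (4.3) at the ends of each window. Since $n$ and $\tau$ are bounded by fixed powers of $1/\epsilon$, the lemma follows. $\Box$

Next we decompose the gas. Choose a real $\theta\in C_0^\infty(1/2,2)$ with $\sum_{\kappa\in2^{\mathbb Z}}\theta(k/\kappa)^2=1$ for $k>0$. Let $Y$ run over an orthonormal basis of spherical harmonics, with $\ell$ the degree of $Y$. For $d=1$ there are two basis vectors, and we assign $\ell=0$ to both. For $\xi=(\kappa,Y)$ define
$$\tilde e_\xi(k\omega)=(2\pi)^{-1/2}k^{1-d/2}\,\theta(k/\kappa)\,Y(\omega).$$
Then $\|e_\xi\|^2=C\kappa^2$. Plancherel's theorem in the energy $E=k^2/2$ gives, in the weak sense,
$$\int_{\mathbb R}dT\,|e^{iTh_0}e_\xi\rangle\langle e^{iTh_0}e_\xi|=\theta(k/\kappa)^2\otimes|Y\rangle\langle Y|.\tag{4.11}$$
The sum of these operators over $\xi$ is the identity.

Let $G=(2\pi)^{d/2}\tilde g(p)$ be the convolution with $g$, so that $N\sigma=\lambda\epsilon\,G1_\Lambda G^*$. Put
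$$u_\xi=\sqrt\lambda\,Ge_\xi,\qquad\mathcal A=\{\xi:\ \kappa_*\le\kappa\le L,\ \ell\le L^2\}.$$
We have $\|u_\xi\|^2\le C\kappa^2(1+\kappa)^{-4}$. There are at most $CL^4$ harmonics with $\ell\le L^2$, and at most $CL$ dyadic scales in $[e^{-L},L]$. Therefore
$$\sum_{\mathcal A}\|u_\xi\|^2(1+\kappa^{-1})\le CL^4,\qquad\sum_{\mathcal A}\|u_\xi\|^2w_\kappa\le CL^8.\tag{4.12}$$
The part of the gas that reaches the heavy particle will be described by
$$\Gamma=\epsilon\sum_{\xi\in\mathcal A}\int_0^\tau dT\,|e^{iTh_0}u_\xi\rangle\langle e^{iTh_0}u_\xi|,\qquad\bar n=\mathrm{Tr}\,\Gamma\le CL^{17/4}.$$
By (2.3), $N\ge\lambda/\epsilon$, which is much larger than $L^5$.

**Lemma 7.** *There is a density matrix $\sigma'$, with a purification $v\in H^2$ satisfying (4.7), such that*
$$\|N\sigma-\Gamma-(N-\bar n)\sigma'\|_1\le C\epsilon L^{23}.\tag{4.13}$$

**Proof.** Call a pair $(\xi,T)$ *near* if
$$e^{-L}\le\kappa\le L,\qquad\ell\le L^2,\qquad-w_\kappa\le T\le\tau+w_\kappa .$$
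Using (4.11), split the identity into positive operators $B_1+B_2+B_3$. Here $B_1$ comes from $\mathcal A\times[0,\tau]$, $B_2$ from the other near pairs, and $B_3$ from all remaining pairs. Then $N\sigma=\sum_i\Gamma_i$, where $\Gamma_i=\lambda\epsilon\,G1_\Lambda B_i1_\Lambda G^*$.

For $(\xi,T)\in\mathcal A\times[0,\tau]$, each $\mathbf k$-derivative of $e^{iTk^2/2}\tilde e_\xi$ costs a factor at most $CL^2/\epsilon$. By (2.3), $e^{iTh_0}e_\xi$ is then negligible outside $\Lambda$, and $\|\Gamma_1-\Gamma\|_1=O(\epsilon^\infty)$. Next,
$$\mathrm{Tr}\,\Gamma_2\le C\epsilon L^4\Big(\sum_{e^{-L}\le\kappa\le L}\kappa^2w_\kappa+\tau\sum_{\kappa<\kappa_*}\kappa^2\Big)\le C\epsilon L^{23}.$$
Taking traces, we get $|\mathrm{Tr}\,\Gamma_3-(N-\bar n)|\le C\epsilon L^{23}$. Thus $\sigma'=\Gamma_3/\mathrm{Tr}\,\Gamma_3$ satisfies (4.13). Also $N\sigma'\le2\Gamma_3\le2N\sigma$, so $v\in H^2$.

It remains to prove (4.7). For $|\beta|\le1$ define $\varphi_\beta$ by
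$$\tilde\varphi_\beta(\mathbf k)=\mathbf k^\beta\,\overline{\tilde g(\mathbf k)}\,e^{isk^2/2-i\mathbf k\cdot r}.$$
Then $|\partial^\beta(e^{-ish_0}Gu)(r)|=|\langle\varphi_\beta,u\rangle|$ for every $u$. Hence
$$\mu(r,s)\le2\lambda\epsilon\sum_{|\beta|\le1}\langle1_\Lambda\varphi_\beta,B_31_\Lambda\varphi_\beta\rangle\le C\epsilon .$$
Now let $|r|\le5L$ and $0\le s\le\tau$. Since $\||y|^m\varphi_\beta\|\le C_m(L/\epsilon)^m$, the factors $1_\Lambda$ can be removed with a negligible error. We estimate $\langle\varphi_\beta,B_3\varphi_\beta\rangle$ in three parts.

- The scales $\kappa<e^{-L}$ and $\kappa>L$ contribute at most the integral of $|\tilde\varphi_\beta|^2$ over $\{k\le2e^{-L}\}\cup\{k\ge L/2\}$. This is negligible.
- The harmonics with $\ell>L^2$ contribute at most $L^{-8m}\|\Delta_\omega^m\tilde\varphi_\beta\|^2\le C_mL^{-4m}$, because the spherical Laplacian $\Delta_\omega$ does not act on $e^{isk^2/2}$.
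- The other pairs have $\kappa\le L$ and $|T-s|\ge w_\kappa$.

For the last group, write
$$\langle e^{iTh_0}e_\xi,\varphi_\beta\rangle=(2\pi)^{-1/2}\int dE\,e^{i(s-T)E}\langle Y,Z_\kappa(E)\rangle,$$
$$Z_\kappa(E)(\omega)=k^{d/2-1}\theta(k/\kappa)\,(k\omega)^\beta\,\overline{\tilde g(k\omega)}\,e^{-ik\omega\cdot r}.$$
Each derivative $\partial_E=k^{-1}\partial_k$ costs at most $CL^2/\kappa^2$. By Plancherel's theorem, the contribution of the scale $\kappa$ is at most
$$w_\kappa^{-2m}\int\|\partial_E^mZ_\kappa\|^2dE\le C_m\kappa^dL^{-2m}.$$
The sum over $\kappa\le L$ is negligible. $\Box$

Now let $\{(\xi_j,T_j)\}_{j\le n}$ be a Poisson process on $\mathcal A\times[0,\tau]$ with intensity $\epsilon\|u_\xi\|^2dT$, and put $u_j=u_{\xi_j}/\|u_{\xi_j}\|$. The reduced state of the heavy particle in $\Phi(s)$ does not involve $v$ or the windows, so it is defined for every realization. Let $\bar\rho(\epsilon s)$ be its expectation.

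**Lemma 8.** *For $0\le t'\le t$,*
$$\|\bar\rho(t')-\rho^a(t')\|_1\le C\epsilon L^{19},\qquad\mathrm{Tr}\big(1_{|R|>L}\,\bar\rho(t')\big)=O(\epsilon^\infty).$$

**Proof.** The $j$-th collision multiplies the kernel of the reduced state by $\langle S(R')u_j,S(R)u_j\rangle$. Hence $\bar\rho$ solves (2.7) with $F(R-R')$ replaced by $\sum_{\mathcal A}F_\xi(R,R')$, where
$$F_\xi(R,R')=\|u_\xi\|^2-\langle S(R')u_\xi,S(R)u_\xi\rangle .$$
This evolution is an average of quantum channels, so it contracts the trace norm. With $A(R)=S(R)-1$ and $z_\xi(R)=\langle u_\xi,A(R)u_\xi\rangle$,
$$F_\xi(R,R')=-z_\xi(R)-\overline{z_\xi(R')}-\langle A(R')u_\xi,A(R)u_\xi\rangle.\tag{4.14}$$
The last scalar product is a positive definite kernel, and by unitarity its diagonal is $-2\,\mathrm{Re}\,z_\xi(R)$. For a density matrix $\varrho$, the operator with kernel $F_\xi(R,R')\varrho(R,R')$ therefore satisfies
$$\|F_\xi\varrho\|_1\le4\big(\mathrm{Tr}\,|z_\xi(R)|^2\varrho\big)^{1/2}.\tag{4.15}$$
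The kernel of $A(R)$ is $e^{ik(\omega'-\omega)\cdot R}A_k(\omega,\omega')$. For $\ell\ge1$ we use $\Delta_\omega Y=-\ell(\ell+1)Y$ and integrate by parts on the sphere. By (5.3) and the decay of $\tilde g$,
$$|z_\xi(R)|\le C_m\,\kappa^2(1+\kappa)^{-4}\,\ell^{-2m}(1+|R|)^{2m}.\tag{4.16}$$

Let $\mathcal A'$ be the set of all labels with $\kappa_*\le\kappa\le L$, with no restriction on $\ell$. Put $\Theta(k)=\sum_{\kappa_*\le\kappa\le L}\theta(k/\kappa)^2$. If an operator $M$ acts on each sphere through a smooth kernel $M_k$, the sum over $Y$ is a trace, and
$$\sum_{\mathcal A'}\langle u_\xi,Mu_\xi\rangle=\lambda(2\pi)^{d-1}\int_0^\infty k\,dk\,\Theta(k)\int d\omega'\,|\tilde g(k\omega')|^2M_k(\omega',\omega').$$
Apply this to (4.14). The first two terms give a constant. The third gives $-\int\nu'(dq)e^{iq\cdot(R-R')}$, where $\nu'$ is (2.4) with the extra factor $\Theta(k)$. The constant is fixed by $F_\xi(R,R)=0$, so
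$$\sum_{\mathcal A'}F_\xi(R,R')=\int\nu'(dq)\big(1-e^{iq\cdot(R-R')}\big).$$

Let $\rho'$ solve (2.7) with $\nu'$ in place of $\nu$. The positive measure $\nu-\nu'$ has mass at most $C\kappa_*^2$. Hence $\|\rho'(t')-\rho^a(t')\|_1\le Ct\kappa_*^2\le C\epsilon L^{19}$. By (2.9) and $\nu'\le\nu$,
$$\mathrm{Tr}\big(|R|^{2m}\rho'(t')\big)\le C_m(1+t)^{4m}\le C_mL^m.\tag{4.17}$$
In particular $\mathrm{Tr}(1_{|R|>L}\rho')$ is negligible. Finally, Duhamel's formula and (4.15)–(4.17) give, for every $m\ge2$,
$$\|\bar\rho(t')-\rho'(t')\|_1\le\int_0^{t}dt''\sum_{\mathcal A'\setminus\mathcal A}\|F_\xi\rho'(t'')\|_1\le C_m\,t\,L^m\sum_{\ell>L^2}(2\ell+1)\ell^{-2m}\le C_mL^{5-3m}.$$
This is negligible, and both assertions follow. $\Box$

**Proof of theorem 1.** By Lemma 7 and a telescoping sum, we may replace $\sigma$ in (2.2) by $\Gamma/N+(1-\bar n/N)\sigma'$. The total error in trace norm is at most $C\epsilon L^{23}$.

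In the new state, each light particle independently occupies one of the normalized packets $e^{iTh_0}u_\xi/\|u_\xi\|$ with total probability $\bar n/N$. Otherwise it is in the state $\sigma'$. Since $H$ is symmetric in the light particles, we may list the packets first.

Their number $n$ is binomial. Given $n$, their labels have the same law as in the Poisson process of Lemma 8. By Le Cam's inequality ([LC]), the binomial law with parameters $N,\bar n/N$ and the Poisson law with mean $\bar n$ are at total variation distance at most $\bar n^2/N\le C\epsilon L^9$. We may thus compute with the Poisson law.

Let $\mathcal G$ be the event that $n\le L^5$, that $\|u_{\xi_j}\|\ge\epsilon$ for all $j$, and that the windows are disjoint and contained in $[0,\tau]$. The probability of $n>L^5$ is negligible. We bound the other failures by the expected number of offending points or pairs. By (4.12),
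$$\mathbb P(\mathcal G^c)\le O(\epsilon^\infty)+t|\mathcal A|\epsilon^2+2\epsilon\sum_{\mathcal A}\|u_\xi\|^2w_\kappa+2\epsilon t\sum_{\mathcal A\times\mathcal A}\|u_\xi\|^2\|u_{\xi'}\|^2(w_\kappa+w_{\kappa'})\le C\epsilon L^{13}.$$

On $\mathcal G$ each $u_j$ satisfies (4.2) with uniform constants, because $\|Y\|_{C^m}\le C_m(1+\ell)^{m+2}$. Lemma 6 and (4.5) give
$$\|e^{-i\tau K}\Phi(0)-\Phi(\tau)\|\le C\epsilon L^{11}\sum_{j\le n}\kappa_j^{-1}+\epsilon^{-C}\delta^{1/5}+O(\epsilon^\infty).\tag{4.18}$$
By (4.12), the first term has expectation at most $C\epsilon L^{16}$.

For the second term, put $\delta(s)=\|1_{|R|>L}\Phi(s)\|$. The operators $S_j(R)$ and the free motion of the light particles commute with $1_{|R|>L}$. By (4.8), on $\mathcal G$ the function $\delta(s)$ is therefore Lipschitz with constant $\epsilon L^{14}\le1$. Thus
$$\delta^2\le\delta(0)^2+2\int_0^\tau\delta(s)\,ds .$$
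Lemma 8 says that $\mathbb E\,\delta(s)^2$ is negligible, uniformly in $s$. By Jensen's inequality, so is $\epsilon^{-C}\,\mathbb E(1_{\mathcal G}\,\delta^{1/5})$.

For two unit vectors, the trace distance of the reduced states is at most twice the distance of the vectors. Collecting the estimates, we get $\|\rho(t)-\bar\rho(t)\|_1\le C\epsilon L^{23}$. By Lemma 8,
$$\|\rho(t)-\rho^a(t)\|_1\le C\epsilon L^{23}\le C\epsilon^{1-\eta}.\qquad\Box$$

**Proof of theorem 2.** It suffices to consider small $\epsilon$. By linearity we may assume that each $g_j$ is normalized and has momentum support in one dyadic annulus. We apply Lemma 6 with $n=N$, $u_j=g_j$ and $T_j=t_j/\epsilon$, so that $\Phi(\tau)=\psi^a(t)$.

The free motion of the light particles commutes with every $S_j(R)$ and can be factored out. What remains is a product of at most $N$ operators $S_j(R)$ and of free evolutions of the heavy particle over bounded times. On states with bounded light momenta, all $R$-derivatives of $S_j(R)$ are bounded. Hence $\Phi(s)$ is a vector valued Schwartz function of $R$, with seminorms bounded uniformly in $\epsilon$ and $s\le\tau$. In particular $\delta$ is negligible.

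By the smoothness of $A_k$, the norms of $|x|\,(\partial^\beta u_j)^R$ and $|x|\,S(\partial^\beta u_j)^R$ are at most $C(1+|R|)$ for $|\beta|\le1$. Since $Q=-i\nabla_R$ at fixed $x$, at each collision we get
$$\|(D-1)\Phi^\pm\|\le\epsilon\|x\cdot Q\,\Phi^\pm\|\le C\epsilon .$$
Thus $\mathcal E_j\le C\epsilon$, and Lemma 6 gives the theorem. $\Box$

## 5. Appendix: scattering of one wave packet

We first recall the stationary formulas, for $\gamma$ close to 1. In both dimensions the wave operators exist and are complete, so $S_\gamma$ is unitary and $\Omega_\gamma=\Omega'_\gamma S_\gamma$. We denote by $A_k^\gamma$ the kernel of $S_\gamma-1$.

For $d=1$, with $\mathcal R_\gamma(k)=-\gamma\alpha/(\gamma\alpha-ik)$, one has ([AGH-KH])
$$\Omega_\gamma u(x)=u(x)+\frac1{\sqrt{2\pi}}\int d\mathbf k\,\tilde u(\mathbf k)\,\mathcal R_\gamma(k)e^{ik|x|},\qquad A^\gamma_k(\omega,\omega')=\mathcal R_\gamma(k).\tag{5.1}$$

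For $d=3$, let $\mathcal C(k)$ be the compact operator on $L^2(|x|\le a)$ with kernel $e^{ik|x-y|}V(y)/(2\pi|x-y|)$. Our assumption at zero energy means that $1+\mathcal C(0)$ is invertible. For $V\ge0$ this is automatic, since $\mathcal C(0)$ has the same nonzero eigenvalues as the positive operator $V^{1/2}h_0^{-1}V^{1/2}$.

It is standard ([RS, Section XI.6], [Ag]) that $1+\mathcal C(k)$ is invertible for $k>0$, that $\|\mathcal C(k)\|\to0$ as $k\to\infty$, and that
$$\Omega_\gamma u(x)=u(x)-\frac1{(2\pi)^{3/2}}\int d\mathbf k\,\tilde u(\mathbf k)\int dy\,\frac{e^{ik|x-y|}}{2\pi|x-y|}\,U_\gamma(y,\mathbf k),\tag{5.2}$$
$$A^\gamma_k(\omega,\omega')=-\frac{ik}{4\pi^2}\int dy\,e^{-ik\omega\cdot y}\,U_\gamma(y,k\omega'),\tag{5.3}$$
where $U_\gamma(\cdot,\mathbf k)=\gamma V(1+\gamma\mathcal C(k))^{-1}e^{i\mathbf k\cdot(\cdot)}$.

By continuity, $(1+\gamma\mathcal C(k))^{-1}$ is bounded uniformly for $k\ge0$ and $\gamma$ near 1. Every $k$-derivative of $\mathcal C(k)$ is also uniformly bounded. Hence all derivatives of $U_\gamma(\cdot,k\omega')$ in $k$ and $\gamma$ are uniformly bounded in $L^2(|y|\le a)$.

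In both dimensions,
$$\|\psi\|_{H^{5/4}}\le C(\|h_\gamma\psi\|+\|\psi\|),\qquad\psi\in D(h_\gamma).\tag{5.4}$$
For $d=3$ the domain is $H^2$. For $d=1$ we use $(h_0+1)\psi=(h_\gamma+1)\psi-\gamma\alpha\psi(0)\delta_0$, together with $\gamma\alpha|\psi(0)|^2\le\langle\psi,h_\gamma\psi\rangle$ and $\delta_0\in H^{-3/4}$.

**Lemma 9.** *Let $u$ be a $\kappa$-packet, $w=w_\kappa$ and $\gamma\in\{c,1\}$.*

*(i) The functions $u(\cdot+y)$ with $|y|\le L$, and $S_\gamma u$, are $\kappa$-packets. Moreover $\|(S_c-S)u\|\le C\epsilon(1+\kappa)$.*

*(ii) For $|s|\ge w$, $\ s^2\|u_s\|_{H^1(|x|<6L)}=O(\epsilon^\infty)$.*

*(iii) For $s\ge w$, $\ \|\Omega_\gamma u_{-s}-u_{-s}\|+\|\Omega_\gamma u_s-(S_\gamma u)_s\|=O(\epsilon^\infty)$.*

*(iv) For $|s|\le2w$, the norms of $u_s$ and $\Omega_\gamma u_s$ on $\{|x|>L^4/\kappa\}$ are $O(\epsilon^\infty)$.*

**Proof.** (i) Both operations preserve the norm and the annulus. A derivative of $e^{i\mathbf k\cdot y}$ costs at most $L$. A $\mathbf k$-derivative of the kernels in (5.1), (5.3) costs at most $C(1+1/\kappa)$. Both factors are bounded by $CL^2/\kappa$. The last claim follows from $|\partial_\gamma A_k^\gamma|\le C(1+k)$.

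(ii) Write the Fourier integral for $u_s(x)$ in the variables $E=k^2/2$ and $\omega$, and integrate by parts against $e^{-isE}$. For $|x|\le6L$, each $E$-derivative of the remaining factors costs at most $CL^2/\kappa^2=Cw/L$. Hence
$$|u_s(x)|+|\nabla u_s(x)|\le C_m\epsilon^{-C}L^{-m}(w/|s|)^m .$$
Since $w\le1/\epsilon$, this proves (ii).

(iii) We use Cook's method with the cutoff $\chi$ of Lemma 6, as in [KS]. Since
$$\frac d{ds}e^{ish_\gamma}\chi u_s=ie^{ish_\gamma}[h_0,\chi]u_s,$$
part (ii) shows that $\Omega_\gamma u_{-s}-u_{-s}$ and $\Omega'_\gamma u_s-u_s$ are negligible for $s\ge w$. Apply the second estimate to the packet $S_\gamma u$, and use $\Omega_\gamma u_s=\Omega'_\gamma(S_\gamma u)_s$.

(iv) For $|s|\le2w$, each derivative of $e^{-isk^2/2}\tilde u$ costs at most $CL^3/\kappa$. In the Fourier integral for $u_s$ we integrate by parts in $\mathbf k$. In the scattered waves (5.1), (5.2) we integrate by parts in $k$, against $e^{ik|x|}$ and $e^{ik|x-y|}$ respectively. For $|x|>L^4/\kappa$ we have $|x-y|\ge|x|/2$, and so
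$$|u_s(x)|+|\Omega_\gamma u_s(x)|\le C_m\epsilon^{-C}\Big(\frac{L^3}{\kappa|x|}\Big)^m .$$
Squaring and integrating over $|x|>L^4/\kappa$ gives (iv). $\Box$
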